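\documentclass[12pt,fleqn]{article}
\usepackage{amssymb,amsmath}
\def\i{\mathrm{i}}
\def\e{\mathrm{e}}
\def\dd{\mathrm{d}}
\def\ad{\mathop{\mathrm{ad}}\nolimits}
\def\fg{\mathfrak{g}}
\def\ft{\mathfrak{t}}
\def\fl{\mathfrak{l}}
\def\fm{\mathfrak{m}}
\def\fn{\mathfrak{n}}
\def\fz{\mathfrak{z}}
\def\sj{\mathsf{j}}
\def\sfp{\mathsf{p}}
\def\sk{\mathsf{k}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\title{No zero energy states, from the supersymmetric $x^2y^2$ potential
to the matrix models with $d=2,3,5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the inequality $\||X|\psi\|\,\|H^{1/2}\psi\|\ge c\|\psi\|^2$ for the
supersymmetric $x^2y^2$ potential and for the supersymmetric matrix models in
dimensions $d=2,3,5$ with any compact gauge group. It follows that these
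matrix models have no normalizable zero energy states, as had been
conjectured. For the $x^2y^2$ potential we also show that there is no singular
continuous spectrum and no eigenvalue in $[0,1]$.
\end{abstract}

\section{Introduction}

We consider the operator
\begin{equation}\label{toy}
H=p_x^2+p_y^2+x^2y^2+x\sigma_3+y\sigma_1=Q^2\ ,\qquad
Q=p_x\sigma_3-p_y\sigma_1-xy\sigma_2\ ,
\end{equation}
on ${\rm L}^2(\mathbb R^2)\otimes\mathbb C^2$, together with the matrix models
of which it is a simplified version. The spectrum of (\ref{toy}) is
$[0,\infty)$ \cite{dwln}, and Graf, Hasler and Hoppe \cite{ghh} proved that $0$
is not an eigenvalue. The same has long been conjectured for the matrix models
in dimensions $d=2,3,5$, see \cite{fghhy}.

These models are defined as follows. Let $G$ be a compact connected Lie group
whose Lie algebra $\fg$ has dimension $n\ge1$ and carries an invariant inner
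product $\langle\cdot,\cdot\rangle$. Let $\gamma^1,\dots,\gamma^d$ be real
symmetric matrices of size $2(d-1)$ with
$\{\gamma^s,\gamma^t\}=2\delta^{st}$. Let $\mathcal F$ be the irreducible
module for self-adjoint generators $\Theta_i^A$, ($i\le 2(d-1)$, $A\le n$),
with $\{\Theta_i^A,\Theta_j^B\}=\delta_{ij}\delta^{AB}$. For
$X=(X_1,\dots,X_d)\in\fg^d$ and a coupling constant $g>0$,
\begin{equation}\label{mat}
H=-\Delta+g^2\sum_{s<t}|[X_s,X_t]|^2
+\i g\,\gamma^s_{ij}\langle\Theta_i,[X_s,\Theta_j]\rangle
\equiv-\Delta+g^2V+gH_F\ .
\end{equation}
This operator acts on the $G$-invariant vectors in
${\rm L}^2(\fg^d)\otimes\mathcal F$ and commutes with a representation of
${\rm Spin}(d)$ which rotates $X$ \cite{dwhn,fghhy}. Both (\ref{toy}) and
(\ref{mat}) are nonnegative and essentially self-adjoint on smooth vectors of
compact support, and $H$ denotes the closure. For (\ref{toy}) we put $X=(x,y)$.

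\begin{theorem}\label{main}
Let $H$ be either (\ref{toy}), or (\ref{mat}) with $d\in\{2,3,5\}$ and any $G$.
There is $c>0$, independent of $g$, such that
\begin{equation}\label{unc}
\||X|\psi\|\,\|H^{1/2}\psi\|\ge c\|\psi\|^2\ ,\qquad
\psi\in\mathcal D(H^{1/2})\cap\mathcal D(|X|)\ .
\end{equation}
Moreover, $H$ has no zero modes: $\ker H=\{0\}$.
\end{theorem}

The last statement does not assume $|X|\psi\in{\rm L}^2$. The power of $|X|$ in
(\ref{unc}) cannot be lowered for (\ref{toy}), which has states of extent $R$
and energy $O(R^{-2})$ \cite[Sect.~3]{l}.

The proof in \cite{ghh} commutes $Q$ with $(x^2-y^2)/2$. For the matrix models
we also use a quadratic form $f$, indefinite if $d>2$, and conjugate a
supercharge by $\e^{f}$. This produces a Hamiltonian with discrete spectrum in
each sector of fixed angular momentum. Let $e(g)$ be its lowest eigenvalue for
nonpositive angular momentum. The inequality (\ref{unc}) follows once
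$\inf_g e(g)>0$. For small $g$ this is a statement about harmonic oscillators.
For large $g$ we show, by induction on $\dim G$, that eigenvectors with small
eigenvalue would have to concentrate at $X=0$. The Feynman--Hellmann formula
then shows that $e(g)$ increases whenever it is small, so it cannot approach
zero. No index is computed.

For (\ref{toy}) the result of \cite{ghh} also extends to positive energies. Let
$E_B=\inf\sigma(p_x^2+p_y^2+x^2y^2)$.

\begin{theorem}\label{spec}
The operator (\ref{toy}) has no singular continuous spectrum. Its eigenvalues,
if any, have finite multiplicity and no finite accumulation point. Its spectrum
in $[0,E_B)$ is purely absolutely continuous, and $E_B>1$.
\end{theorem}

We do not know whether (\ref{toy}) has eigenvalues in $[E_B,\infty)$, and our
constant $c$ is not explicit.

We close with earlier work. For $d=2$, $G={\rm SU}(2)$ the absence of zero modes
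was proved in \cite{fh}. For $d=2$, $G={\rm SU}(N)$ an argument based on
explicit solutions of the supercharge equations was put forward in \cite{hy}.
For $d=3,5$, $G={\rm SU}(2)$ there are the index computations \cite{y,ss1}, to
be combined with the invariance theorems \cite{ss2,hh1}, the asymptotic analysis
\cite{fghhy} and recent numerical evidence \cite{bl}. We know of no previous
proof for general $G$ in any of the three dimensions. In another direction,
\cite{gv} excludes zero modes of planar Dirac operators whose mass is an
${\rm L}^p$ perturbation of a constant.

For $d=9$, $G={\rm SU}(N)$ there is exactly one zero mode according to
\cite{oai}. That work also combines a mass deformation, a strong coupling limit
and an induction over clusters, but we use none of its results. Mass
deformations were applied to the problem earlier in \cite{pr,ks}, and
conjugation by $\e^f$ is Witten's device \cite{w}. The complex supercharge below
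goes back to \cite{dwhn}, and its reading as an equivariant differential is as
in \cite{mns}. The free asymptotic dynamics, which appears in
Lemma~\ref{reg}, was derived for ${\rm SU}(N)$ in \cite{hh2}.

\section{Proofs}

Throughout, $C$ denotes constants independent of $g$. Each $H$ is the square of
an operator of Dirac type, so that
$\|H^{1/2}\chi\psi\|\le\|H^{1/2}\psi\|+\||\nabla\chi|\psi\|$ for real
(invariant) cutoff functions $\chi$. The last statement of Theorem~\ref{main}
follows from (\ref{unc}) by the next lemma.

\begin{lemma}\label{nc}
If (\ref{unc}) holds, then
$\|1(|X|\le\rho)\,1(H\le\epsilon^2\rho^{-2})\|\to0$ as $\epsilon\to0$,
uniformly in $\rho>0$ and $g$.
\end{lemma}

\head{Proof.} Let $\psi$ be a unit vector with $\|H^{1/2}\psi\|\le\epsilon/\rho$
and let $k\in\mathbb N$. For one of the radii $R=2^i\rho$, ($0\le i<k$), the norm
of $\psi$ on $\{R\le|X|\le2R\}$ is at most $k^{-1/2}$. Let $\chi=1$ on
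$\{|X|\le R\}$, $\chi=0$ on $\{|X|\ge2R\}$ and $|\nabla\chi|\le1/R$. Then
$c\|\chi\psi\|\le2R\|H^{1/2}\chi\psi\|\le2^k\epsilon+2k^{-1/2}$. Let
$\epsilon\to0$ and then $k\to\infty$. \hfill$\square$

\head{Proof of Theorem \ref{spec}, and of Theorem \ref{main} for (\ref{toy}).}
As in \cite{sim}, the bound $p_x^2+x^2y^2\ge|y|$ and its mirror image give
$p_x^2+p_y^2+x^2y^2\ge\frac12(p_x^2+|x|+p_y^2+|y|)$. Hence
$E_B\ge1.018\ldots$, the modulus of the first zero of ${\rm Ai}'$.

Following \cite{ghh}, let $h(0)=0$, $h'(x)=\max(-M,\min(x,M))$ and
$F=h(y)-h(x)$. Then $\i[Q,F]=-h'(x)\sigma_3-h'(y)\sigma_1$ is bounded and commutes
with $F$, and
\[
H+\i[Q,F]\ge p_x^2+p_y^2+x^2y^2-(|x|-M)_+-(|y|-M)_+\equiv H_M\ .
\]
The proof of \cite[Theorem 1]{ghh} shows that $H_{M_0}\ge0$ for some $M_0$. For
$M\ge2M_0$ we have $H_M-H_{M_0}\ge M/2-M_0$ outside the square $[-M/2,M/2]^2$,
while $H_M$ is the bosonic operator inside $[-M,M]^2$. Let $\chi$ equal $1$ on
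the first square and be supported in the second. The IMS formula gives
\begin{equation}\label{mou}
Q^2+\i[Q,F]\ge E_B\chi^2+(M/2-M_0)(1-\chi^2)-CM^{-2}\ .
\end{equation}
The operator $\chi1_I(Q)$ is compact for any bounded open interval $I$. For large
$M$ we thus obtain $1_I(Q)\,\i[Q,F]\,1_I(Q)\ge\theta1_I(Q)+K$ with $\theta>0$ and
$K$ compact. If $\bar I\subset(-\sqrt{E_B},\sqrt{E_B})$ we may take $K=0$. The
group $\e^{\i tF}$ preserves $\mathcal D(Q)$. By Mourre's theorem \cite{m}, $Q$
has no singular continuous spectrum in $I$, its eigenvalues there are locally
finite in number counting multiplicity, and there are none if $K=0$. This proves
Theorem~\ref{spec}.

For large $M$ the right side of (\ref{mou}) is at least $1$, and $|F|\le M|X|$.
So $1\le\|Q\psi\|^2+2M\|Q\psi\|\,\||X|\psi\|$ for unit vectors $\psi$. This gives
(\ref{unc}) unless $\|Q\psi\|^2\ge1/2$ and $\||X|\psi\|\le1$. In that case
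$\|\nabla\psi\|^2\le\|Q\psi\|^2+1\le3\|Q\psi\|^2$, and Heisenberg's inequality
applies. \hfill$\square$

\medskip
From now on $H$ is (\ref{mat}), and $Q$ will denote a supercharge for it.

\head{The supercharge.} Put $Z=X_1+\i X_2$ and $Y_a=X_{a+2}$, ($1\le a\le d-2$),
and extend $\langle\cdot,\cdot\rangle$ bilinearly. We realize $\mathcal F$ as the
exterior algebra whose orthonormal generators are the components of
$\lambda_0=\frac12\dd\bar Z$ and $\lambda_a=\dd Y_a$. States are then invariant
differential forms. Let $\delta$ be the exterior derivative with $\dd Z$ set to
zero. Let $\iota$ be the odd derivation which kills functions and satisfies
$\iota\,\dd\bar Z=[Z,\bar Z]$, $\iota\,\dd Y_a=[Z,Y_a]$. Put
$W=\langle Y_1,[Y_2,Y_3]\rangle$ if $d=5$ and $W=0$ otherwise, and
\[
Q=\delta+g\,\delta W+g\,\iota\ ,
\]
where forms act by exterior multiplication. The operator $Q^2=g\{\delta,\iota\}$
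is the infinitesimal gauge transformation with parameter $gZ$. It vanishes on
invariant forms.

We check that $\{Q,Q^*\}=H$. We have $\{\delta,\delta^*\}=-\Delta$ and
$\{\iota,\iota^*\}+|\nabla W|^2=V$. With
$\Lambda=(\lambda_0^*,\dots,\lambda_{d-2}^*,\lambda_0,\dots,\lambda_{d-2})$, the
terms linear in $g$ add up to $g\langle\Lambda_i^*,[\Gamma_{ij}(X),\Lambda_j]\rangle$,
where
\begin{equation}\label{gam}
\Gamma=\begin{pmatrix}A&S\\-\bar S&-A\end{pmatrix},\qquad
S=\begin{pmatrix}Z&Y^T\\Y&-\bar Z\,1_{d-2}\end{pmatrix}.
\end{equation}
The block $S$ comes from $\{\delta,\iota^*\}$ and the block $A$ from the Hessian of
$W$. Thus $A=0$ for $d=2,3$, while $A_{ab}=-\varepsilon_{abc}Y_c$ and
$A_{0j}=A_{j0}=0$ for $d=5$. If $X$ is replaced by $\xi\in\mathbb R^d$, then
$\Gamma(\xi)^*=-\Gamma(\xi)$ and $\Gamma(\xi)^2=-|\xi|^2$. In terms of the real
and imaginary parts $\Theta$ of $\sqrt2\,\lambda$, the matrix $\Gamma(\xi)$ becomes
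$\i\gamma^s\xi_s$ with real symmetric $\gamma^s$. Such $\gamma^s$ are unique up to
orthogonal conjugation and an overall sign, which $X\to-X$ absorbs. Hence
$H=(Q+Q^*)^2$ on invariant forms. Essential self-adjointness of this square, and
of $\tilde H$ below, follows from \cite{ch}.

We assign the degrees $2,-2,0,-1,1$ to $Z,\bar Z,Y_a,\lambda_0,\lambda_a$, so that
$Q$ has degree $1$. If $N_j$ counts the factors $\lambda_j$, then
\[
J\equiv\deg+\tfrac12(3-d)n
=2(Z\cdot\partial_Z-\bar Z\cdot\partial_{\bar Z})-(N_0-\tfrac n2)
+\textstyle\sum_a(N_a-\tfrac n2)
\]
commutes with $H$ and $|X|$. The antiunitary map which sends $X$ to $-X$ and fixes
the $\Theta$'s commutes with $G$, $H$ and $|X|$, and reverses $J$.

\head{The mass deformation.} Let
\[
f=\tfrac12\Bigl(|Z|^2+\sum_a\nu_a|Y_a|^2\Bigr)\ ,\qquad
\nu=-1\ \ (d=3)\ ,\qquad \nu=(-1,-1,2)\ \ (d=5)\ .
\]
Then $|f|\le|X|^2\le|\nabla f|^2\le4|X|^2$. The choice for $d=5$ ensures that
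$\nabla f\cdot\nabla W=(\nu_1+\nu_2+\nu_3)W=0$. As a result,
$Q_\mu=\e^{-\mu f}Q\e^{\mu f}=Q+\mu\,\delta f$ satisfies
\begin{equation}\label{hmu}
H_\mu\equiv\{Q_\mu,Q_\mu^*\}=H+\mu^2|\nabla f|^2+\mu(B-J)
\end{equation}
with the constant matrix $B=3(N_0-\frac n2)+\sum_a(2\nu_a+1)(N_a-\frac n2)$. We
write $\tilde Q$ and $\tilde H(g)$ for the case $\mu=1$. A dilation of $X$
transforms $H_\mu$ into $\mu\tilde H(g\mu^{-3/2})$ and $\mu|X|^2$ into $|X|^2$.

For $g=0$, and with any Euclidean space in place of $\fg$,
\begin{align}
\tilde H(0)={}&\sum_A(2\partial_{\bar Z^A}+Z^A)^*(2\partial_{\bar Z^A}+Z^A)+4N_0
\nonumber\\
&+\sum_a\bigl(-\Delta_{Y_a}+\nu_a^2|Y_a|^2+\nu_a(2N_a-n)\bigr)\ .\label{free}
\end{align}
Its kernel consists of the square integrable forms
\begin{equation}\label{ker}
h(Z)\,\e^{-(|Z|^2+\sum_a|\nu_a||Y_a|^2)/2}\prod_{\nu_a<0}\dd^nY_a\ ,\qquad
h\ \textrm{entire}\ ,
\end{equation}
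and on this kernel $J\ge n/2$.

On the subspace $J\le1$ we have $\tilde H\ge H+|X|^2+|J|-C$, so $\tilde H$ has
compact resolvent there. By a {\em low state} we mean a normalized joint
eigenvector of $\tilde H$ and $J$, both eigenvalues being at most $1$. Low states
are smooth and satisfy
\begin{equation}\label{apr}
\|J\psi\|+\|H^{1/2}\psi\|+\||X|^2\psi\|\le C\ .
\end{equation}
The last bound follows from
$(\chi\psi,\tilde H\chi\psi)\le\|\chi\psi\|^2+\||\nabla\chi|\psi\|^2$ with
$\chi=\min(|X|,R)$. Using $\chi^2$ in place of $\chi$ one sees that $f\psi$ is in
the form domain of $\tilde H$.

\begin{proposition}\label{conc}
Let $G$ be semisimple, and assume (\ref{unc}) for all semisimple groups of smaller
dimension. If $g_k\to\infty$ and $\psi_k$ are low states of $\tilde H(g_k)$ whose
eigenvalues tend to $0$, then $\||X|\psi_k\|\to0$.
\end{proposition}

\head{Proof of Theorem \ref{main} for (\ref{mat}).} If $\fg$ has a center
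$\fz\ne0$, then $H\ge-\Delta_{\fz^d}$ and (\ref{unc}) is Heisenberg's inequality.
So let $G$ be semisimple. We use induction on $\dim G$, which makes
Proposition~\ref{conc} available. Let $e(g)$ be the lowest eigenvalue of
$\tilde H(g)$ on $J\le0$. We claim that
\begin{equation}\label{gap}
e_*\equiv\inf_{g>0}e(g)>0\ .
\end{equation}
First, $\liminf_{g\to0}e(g)>0$. Otherwise, by (\ref{apr}) and
$H\ge-\Delta-Cg|X|$, a sequence of low states would converge in norm to a zero
mode of $\tilde H(0)$ with $J\le0$, contrary to (\ref{ker}).

Next, the operators $H_\mu$ at coupling $1$ and fixed $J$ form an analytic family
of type (B) for $\mu>0$ \cite[Ch.~VII, \S4]{k}. So $E(\mu)=\mu e(\mu^{-3/2})$ is
continuous and piecewise analytic. Suppose $e\le1$, and let $\psi$ be a normalized
eigenvector belonging to the analytic branch $E(\mu)$. Since
$\partial_\mu Q_\mu=[Q_\mu,f]$ and $\partial_\mu Q^*_\mu=-[Q^*_\mu,f]$,
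\[
E'=2\,{\rm Re}\bigl((Q_\mu^*Q_\mu-Q_\mu Q_\mu^*)\psi,f\psi\bigr)
-2(Q_\mu\psi,fQ_\mu\psi)+2(Q_\mu^*\psi,fQ_\mu^*\psi)\ .
\]
The vectors $Q_\mu\psi$, $Q_\mu^*\psi$ and $(Q_\mu^*Q_\mu-Q_\mu Q_\mu^*)\psi$ lie in
the eigenspace of $E$, and each has a definite $J\le1$. The last has norm $E$, and
$\|Q_\mu\psi\|^2+\|Q_\mu^*\psi\|^2=E$. Let $s(g)$ be the supremum of
$\||X|\varphi\|^2$ over the low states $\varphi$ of $\tilde H(g)$ with eigenvalue
$e(g)$. With $g=\mu^{-3/2}$ we obtain $|\mu E'|\le4s(g)E$, that is,
\begin{equation}\label{ode}
\bigl|\tfrac32g\,e'(g)-e(g)\bigr|\le4s(g)\,e(g)\qquad\textrm{if }e(g)\le1\ .
\end{equation}
By (\ref{apr}) we have $s(g)\le C$, so Gronwall's lemma gives $e(g)>0$ for all $g$.
By Proposition~\ref{conc} there are $g_0$ and $e_0\in(0,1)$ such that $s(g)\le1/4$
whenever $g\ge g_0$ and $e(g)\le e_0$. At such points $e'(g)\ge0$ by (\ref{ode}).
Hence $e(g)\ge\min(e_0,e(g_0))$ for $g\ge g_0$, and (\ref{gap}) follows.

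Now $\tilde H=(\tilde Q+\tilde Q^*)^2\le2H+8|X|^2$. So $2H+8|X|^2\ge e_*$ on
$J\le0$, then on $J\ge0$ by the antiunitary symmetry, and therefore everywhere. As
this holds for all $g$, scaling gives $2H+8\mu^2|X|^2\ge e_*\mu$ for all $\mu>0$.
Optimizing in $\mu$ yields (\ref{unc}) with $c=e_*/8$. \hfill$\square$

\medskip
It remains to prove Proposition~\ref{conc}. Fix a maximal torus $T$, with Lie
algebra $\ft$ of dimension $r$. Its orthogonal complement is a sum of planes
$\fm_\alpha$, indexed by the positive roots. On $\fm_\alpha$ an element $t\in\ft$
acts as $\alpha(t)I$, where $I$ is a rotation by a right angle. For $x\in\ft^d$ we
write $z=x_1+\i x_2$ and $\alpha(x)\in\mathbb R^d$, and we put
$\pi(z)=\prod_{\alpha>0}\alpha(z)$. We call $x$ {\em adapted} if $\alpha(z)\ne0$
whenever $\alpha(x)\ne0$. Any $x$ becomes adapted after a generic rotation in
${\rm SO}(d)$.

Let $x_0$ be adapted, let $L$ be its centralizer, which is connected, and write
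$\fg=\fl\oplus\fm$. Then $\ad z_0$ is invertible on $\fm_{\mathbb C}$. For
$X'=(Z',Y')\in\fl^d$ and $u=(y,Y'')\in\fn\equiv\fm\oplus\fm^{d-2}$ we define
$X(X',u)$ by
\begin{equation}\label{slice}
Z=\e^{\i\ad y}Z'\ ,\qquad Y=Y'+Y''\ .
\end{equation}
This map is $L$-equivariant, and its tangent space at $(x_0,0)$ is complementary
to that of the orbit of $x_0$. A small $L$-invariant neighborhood $\Sigma$ of
$(x_0,0)$ is therefore a slice: $\mathcal U=G\cdot X(\Sigma)$ is open and
diffeomorphic to $G\times_L\Sigma$. Invariant forms on $\mathcal U$ are determined
by their values on the slice, and
$\|\psi\|^2=\int_\Sigma|\psi|^2\varrho\,\dd X'\dd u$ with $\varrho$ smooth and
positive. Let $Q_L$ be the supercharge of the model with gauge group $L$.

\begin{lemma}\label{red}
If $\Sigma$ is small enough, there are linear maps $R,R^\sharp$ from smooth invariant
forms with compact support in $\mathcal U$ to smooth $L$-invariant forms on $\fl^d$
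with the following properties. They are bounded in ${\rm L}^2$ uniformly in $g$, they
do not enlarge supports in the variable $X'$, and
\begin{gather}
RQ=Q_LR\ ,\qquad R^\sharp Q^*=Q_L^*R^\sharp\ ,\nonumber\\
\bigl|\,\|\psi\|^2-(R^\sharp\psi,R\psi)\bigr|\le Cg^{-1/2}\|\psi\|\,\|H^{1/2}\psi\|\ .
\label{pair}
\end{gather}
\end{lemma}

\head{Proof.} {\em Step 1: $Q$ splits exactly on the slice.} On forms over $\Sigma$
let $\delta$ be the exterior derivative with $\dd Z'=0$, and let
$\iota\,\dd v=[Z',v]$ for $v=\bar Z',Y',u$. Then $\{\delta,\iota\}=0$ on
$L$-invariant forms. For a form with polynomial coefficients we may treat $Z$ and
$\bar Z$ as independent and substitute
\[
\sigma:\quad(Z,\bar Z,Y)=\bigl(Z',\ \e^{-2\i\ad y}\bar Z',\
\e^{-\i\ad y}(Y'+Y'')\bigr)\ .
\]
The pullback $\sigma^*$ commutes with $\delta$, because the first component is $Z'$.
It commutes with $\iota$, because the other components are $L$-equivariant and do
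not involve $Z'$.

An invariant polynomial form $\psi$ is invariant under the complexification of $G$,
and $\sigma$ is $\e^{-\i\ad y}$ applied to the real point (\ref{slice}). Hence
$\sigma^*\psi$ is obtained from the value $\psi(X(X',u))$ by the linear substitution
\[
(\dd\bar Z,\dd Y)\mapsto\e^{\i\ad y}\,
\delta\bigl(\e^{-2\i\ad y}\bar Z',\ \e^{-\i\ad y}(Y'+Y'')\bigr)\ .
\]
At $u=0$ this equals $(\dd\bar Z'-2\i[\dd y,\bar Z'],\ \dd Y'+\dd Y''-\i[\dd y,Y'])$,
so it is invertible near $(x_0,0)$. We use this description to define $\sigma^*$ on
all smooth invariant forms. It still commutes with $\delta$ and $\iota$, since
invariant polynomial forms are locally $C^1$-dense.

We have $\sigma^*W=W(Y')+U$, where $U$ vanishes to second order at $u=0$. The
invariant $1$-form
\[
\beta=\Bigl\langle(\ad Z')^{-1}\dd u,\int_0^1(\nabla_uU)(X',tu)\,\dd t\Bigr\rangle
\]
satisfies $\iota\beta=U$, hence $\iota\delta\beta=-\delta U$. So multiplication by
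$\e^{-\delta\beta}$ removes the term $g\,\delta U$ from the supercharge. The map
$\Phi=\e^{-\delta\beta}\sigma^*$ is an equivariant bundle isomorphism, independent of
$g$. Put $\psi^\flat=\Phi\psi$ and $\psi^\sharp=\varrho\,(\Phi^*)^{-1}\psi$. Then
$(\varphi^\sharp,\psi^\flat)=(\varphi,\psi)$, the left side being the flat inner
product on $\fl^d\times\fn$, and
\begin{equation}\label{split}
(Q\psi)^\flat=(Q_L+q)\psi^\flat\ ,\qquad
(Q^*\psi)^\sharp=(Q_L+q)^*\psi^\sharp\ .
\end{equation}
Here $q=q(Z')=\dd_u+g\,\iota_{[Z',u]}$ acts on forms over $\fn$ and depends
holomorphically on $Z'$.

{\em Step 2: the transverse operator.} Take $g=1$ first, and let $q_0=q(z_0)$ and
$\Box(Z')=\{q(Z'),q_0^*\}$. The space $\fn$ is a sum of planes on which
$\ad z_0=\zeta I$ with $\zeta\ne0$. Accordingly, $\Box(z_0)$ is a sum of oscillators
\[
-\Delta+|\zeta|^2|u|^2+2(\bar\zeta\,\dd u_1\dd u_2+\textrm{h.c.})\ .
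\]
Its kernel is spanned by an even Gaussian form whose $0$-form part does not vanish.
The difference $\Box(Z')-\Box(z_0)$ is multiplication by a matrix polynomial bounded
by $C|Z'-z_0|(1+|u|^2)$. So for $Z'$ near $z_0$ the spectrum of $\Box(Z')$ near $0$
gives a Riesz projection $P$ of rank one, which is holomorphic and $L$-equivariant in
$Z'$. The resolvent of this globally elliptic operator preserves Schwartz space.

The square $q^2$ is a complex combination of generators of $L$, so it commutes with
$q_0^*$. The square $q_0^{*2}$ is a combination of generators of the center of $L$, so
it commutes with $q$. Hence $q$ and $q_0^*$ commute with $\Box$ and with $P$. They are
odd and $P$ has even one-dimensional range, so their products with $P$ vanish. In
particular $\Box P=0$. Therefore the bounded operator $\sk=q_0^*(\Box+P)^{-1}$
satisfies
\begin{equation}\label{hom}
\{q,\sk\}=1-\sj\,\sfp\ ,\qquad q\,\sj=0\ ,\qquad\sfp\,q=0\ .
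\end{equation}
Here we wrote $P=\sj\,\sfp$, where $\sfp$ is a functional and $\sj$ is the form in the
range of $P$ whose $0$-form part equals $1$ at $u=0$.

For general $g$, the unitary dilation $u\to g^{1/2}u$ of the coefficients transforms
$q$ into $g^{1/2}$ times the above. So (\ref{hom}) holds with
$\|\sj\|+\|\sfp\|\le C$ and $\|\sk\|\le Cg^{-1/2}$.

{\em Step 3.} The objects $\sj,\sfp,\sk$ depend on $X'$ only through $Z'$, and
holomorphically. So they commute with $Q_L$ in the graded sense. Put
$R\psi=\sfp\,\psi^\flat$ and $R^\sharp\psi=\sj^*\psi^\sharp$. The intertwining
relations follow from (\ref{split}) and (\ref{hom}), and so does
\[
\|\psi\|^2-(R^\sharp\psi,R\psi)
=((Q^*\psi)^\sharp,\sk\,\psi^\flat)+(\psi^\sharp,\sk\,(Q\psi)^\flat)\ ,
\]
which gives (\ref{pair}). \hfill$\square$

\medskip
In the next two lemmas $G$ is as in Proposition~\ref{conc}, $g_k\to\infty$, and
$\psi_k$ are smooth invariant unit vectors with $\|H^{1/2}\psi_k\|\le C$. We assume that
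$|\psi_k|^2\dd X$ converges weakly to a probability measure $\mathbb P$. These
assumptions are preserved by ${\rm Spin}(d)$.

\begin{lemma}\label{sing}
The set of points conjugate to some $x\in\ft^d\setminus\{0\}$ with $\alpha(x)=0$ for
some root $\alpha$ has $\mathbb P$-measure zero.
\end{lemma}

\head{Proof.} Let $x_0$ be such a point of $\ft^d$. After a rotation we may assume it
is adapted. Write $\fl=\fz\oplus\fl'$ with $\fz$ central and $\fl'$ semisimple. Then
$0<\dim\fl'<n$ and $Q_L=Q_{\fz}+Q_{L'}$. Let $\hat X$ be the component of $X'$ in
$(\fl')^d$, and put
\[
\Pi=1(H_{L'}\le\epsilon^2\rho^{-2})\ ,\qquad K=Q_{L'}^*H_{L'}^{-1}(1-\Pi)\ .
\]
Then $\{Q_L,K\}=1-\Pi$ and $\|K\|\le\rho/\epsilon$. For smooth invariant $\psi$ with
compact support in $\mathcal U\cap\{|\hat X|\le\rho\}$, Lemma~\ref{red} gives
\[
(R^\sharp\psi,R\psi)=(R^\sharp\psi,\Pi R\psi)+(R^\sharp Q^*\psi,KR\psi)
+(R^\sharp\psi,KRQ\psi)\ .
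\]
By the induction hypothesis and Lemma~\ref{nc}, we can fix $\epsilon$, independently of
$\rho$ and $g$, so that the first term on the right is at most $\frac12\|\psi\|^2$ in
modulus. With (\ref{pair}) we get
\[
\|\psi\|\le C(\rho+g^{-1/2})\|H^{1/2}\psi\|\ .
\]
Apply this to $\psi=\chi\,\chi_1(|\hat X|/\rho)\psi_k$. Here $\chi$ is an invariant
cutoff in $\mathcal U$ equal to $1$ near $x_0$, and $\chi_1$ equals $1$ on $[0,\frac12]$
and $0$ on $[1,\infty)$. As $k\to\infty$ we find
\[
\mathbb P(\chi=1,\ \hat X=0)\le
C\rho^2+C\,\mathbb P(\mathcal U\cap\{\rho/2\le|\hat X|\le\rho\})\ .
\]
The right side tends to $0$ with $\rho$. The set on the left contains the orbits of all
$x\in\ft^d$ near $x_0$ with centralizer $L$. Countably many such sets cover the set in
the lemma. \hfill$\square$

\begin{lemma}\label{reg}
Let $\mathcal R=\{x\in\ft^d\mid\pi(z)\ne0\}$. There is a Weyl invariant form $\phi$ on
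$\mathcal R$ such that $\mathbb P$ is given on $G\cdot\mathcal R$, in terms of local
representatives $x$ of the orbits, by
\[
w|\phi|^2\dd x\ ,\qquad w={\rm const}\cdot|\pi(z)|^{3-d}\ .
\]
If all $\psi_k$ have the same degree, then $\phi$ has that degree. If $\tilde Q\psi_k$
and $\tilde Q^*\psi_k$ tend to zero in norm, then
\begin{equation}\label{eff}
(\delta+\delta f)\phi=0\ ,\qquad(\delta+\delta f)^*(w\phi)=0\qquad\textrm{on }\mathcal R\ .
\end{equation}
\end{lemma}

\head{Proof.} {\em Step 1: the profile.} All points of $\mathcal R$ are adapted, with
$L=T$, and the coordinates (\ref{slice}) are the same for all of them. Along a
subsequence, the rescaled forms
\[
g_k^{-\dim\fn/4}\,\psi_k\bigl(X(x,g_k^{-1/2}u)\bigr)
\]
converge weakly in ${\rm L}^2_{\rm loc}(\mathcal R\times\fn)$ to some $\Psi$. This limit is
square integrable over $\fn$, locally in $x$.

Let $\varphi_k$ be the invariant form whose rescaling is a fixed $T$-equivariant test form
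$\varphi$. In the rescaled variables $g_k^{-1}H\varphi_k$ converges in norm to $H_x\varphi$,
where
\[
H_x=\sum_{\alpha>0}\bigl(-\Delta_{\eta_\alpha}+|\alpha(x)|^2|\eta_\alpha|^2\bigr)+H_F(x)\ .
\]
Here $\eta=(\eta_\alpha)$ is the orthogonal projection of the tangent vector $u$ onto
$\bigoplus_\alpha\fm_\alpha\otimes\alpha(x)^\perp$, the normal space of $G\cdot\ft^d$ at $x$.
Indeed, the only terms of order $g$ in $H$ are the second derivatives in $u$ with
coefficients frozen at $u=0$, the Hessian of $V$, and $H_F(x)$. In particular
$\|H^{1/2}\varphi_k\|=O(g_k^{1/2})$, so that $g_k^{-1}(\psi_k,H\varphi_k)\to0$. Hence
$H_x\Psi(x,\cdot)=0$ for almost all $x$.

Fix a root and put $\xi=\alpha(x)$. Its oscillator has $2(d-1)$ variables and ground state
energy $2(d-1)|\xi|$. Its contribution to $H_F(x)$ is $2\,b_i^*(\i\Gamma(\xi))_{ij}b_j$. The
$2(d-1)$ annihilation operators $b_i$ are the components of the $\Lambda_i$ along one
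eigenvector of $I$. The matrix $\i\Gamma(\xi)$ has the eigenvalues $\pm|\xi|$, each $d-1$
times. So the fermionic ground state is a Slater determinant of energy $-2(d-1)|\xi|$.

The constant form $1$ is the Slater determinant of the last $d-1$ modes. The ground state is
therefore even, and its squared overlap with $1$ is the determinant of the lower right block
of $\frac12(1-\i\Gamma(\xi)/|\xi|)$. By (\ref{gam}) this is
\[
\det\tfrac12\bigl(1+\i A(\xi)/|\xi|\bigr)=
\begin{cases}2^{1-d}\ ,&(d=2,3)\ ,\\
2^{-4}|\alpha(z)|^2/|\xi|^2\ ,&(d=5)\ .\end{cases}
\]
We conclude that $\Psi=\phi(x)\wedge\Omega_x$. Here $\phi$ is a form on $\mathcal R$, and
$\Omega_x$ is the Gaussian ground state, involving only the $\fm$-components of $\lambda$ and
normalized to have $0$-form part $1$ at $u=0$.

Put $w=\varrho(x,0)\int|\Omega_x|^2\dd u$. We have
$\varrho(x,0)\dd u={\rm const}\prod_\alpha|\alpha(x)|^2\,\dd\eta$. Each root also contributes
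a Gaussian integral proportional to $|\xi|^{1-d}$ and the inverse of the squared overlap.
This gives $w={\rm const}\cdot|\pi(z)|^{3-d}$.

The form $\phi$ arises from $\Psi$ by setting $u$ and the $\fm$-components of $\lambda$ to
zero. The map (\ref{slice}) is equivariant under the normalizer of $T$ and under
$Z\to\e^{\i t}Z$. Hence $\phi$ is Weyl invariant and inherits the degree.

{\em Step 2: no mass is lost.} Fix $x_0\in\mathcal R$ and a real invariant cutoff $\chi$ in
$\mathcal U$. At $u=0$ the map $\Phi$ fixes the $\ft$-components of $\lambda$, acts separately
on forms in the $\fm$-components, and preserves their $0$-form part. So the rescalings of
$(\chi\psi_k)^\flat$ and $(\chi\psi_k)^\sharp$ converge weakly to $\chi\phi\wedge\Omega^\flat$
and $\chi\phi\wedge\Omega^\sharp$. Here $(\Omega^\sharp,\Omega^\flat)=w$ for each $x$, and
$\Omega^\flat$ has $0$-form part $1$ at $u=0$.

Divide (\ref{split}) by $g_k^{1/2}$ and pass to the limit. With $q,\sj,\sfp,\sk$ now taken at
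$g=1$, we get $q\Omega^\flat=0$ and $q^*\Omega^\sharp=0$ almost everywhere on
$\{\chi\phi\neq0\}$. By (\ref{hom}),
$\Omega^\flat=\sj\,\sfp\,\Omega^\flat+q\,\sk\,\Omega^\flat$. The last term has no $0$-form part
at $u=0$, so $\sfp\,\Omega^\flat=1$. Pairing with $\Omega^\sharp$ then gives
$\sj^*\Omega^\sharp=w$. Thus
\[
v_k\equiv R\chi\psi_k\rightharpoonup\chi\phi\ ,\qquad
v_k^\sharp\equiv R^\sharp\chi\psi_k\rightharpoonup\chi w\phi\ .
\]
These forms are supported in a fixed compact set. Since $Q_T=\delta$, Lemma~\ref{red} shows
that $\delta v_k$ and $\delta^*v_k^\sharp$ are bounded. With $\mathsf r=(1-\Delta)^{-1}$,
\[
(v_k^\sharp,v_k)=(v_k^\sharp,\mathsf rv_k)+(\delta^*v_k^\sharp,\delta^*\mathsf rv_k)
+(v_k^\sharp,\delta^*\mathsf r\,\delta v_k)\ .
\]
The operators $\mathsf r$ and $\delta^*\mathsf r$ are locally compact, so each term passes to
the weak limit. By (\ref{pair}), $\int\chi^2\dd\mathbb P=\int\chi^2w|\phi|^2\dd x$.

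{\em Step 3: the equations.} For an invariant function $F$, the maps $\flat$ and $\sharp$ turn
$\delta F\wedge$ and its adjoint, respectively, into the same operators for $F|_\Sigma$. At $u=0$
the form $\delta(F|_\Sigma)$ has no $\dd u$ component, since $\fn$ contains no $T$-invariant
vector. Apply $R$ to
\[
Q\chi\psi_k=(\delta\chi-\chi\,\delta f)\wedge\psi_k+\chi\tilde Q\psi_k
\]
and take weak limits. The result is $\delta(\chi\phi)=(\delta\chi-\chi\,\delta f)\wedge\phi$,
which is the first equation in (\ref{eff}). The second follows in the same way from $R^\sharp$
and $Q^*$. \hfill$\square$

\begin{lemma}\label{liou}
Let $G$ be semisimple and let $\phi\ne0$ be a Weyl invariant solution of (\ref{eff}) of definite
degree with $\int w|\phi|^2<\infty$. Then $\deg\phi+\frac12(3-d)n\ge n/2$.
\end{lemma}

\head{Proof.} Put $\tau=\pi^{(3-d)/2}\phi$, which is defined up to sign if $d=2$. Holomorphic
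functions of $z$ commute with $\delta$, and antiholomorphic ones with $\delta^*$. So $\tau$ is
square integrable and is annihilated on $\mathcal R$ by $\delta+\delta f$ and by its adjoint. In
particular it is smooth there. The complement of $\mathcal R$ is the union of the walls
$\alpha(z)=0$, which have codimension $2$. Hence there are logarithmic cutoffs
$\chi_\epsilon\to1$, vanishing near the walls, with $\nabla\chi_\epsilon\to0$ in
${\rm L}^2_{\rm loc}$.

Let $d=3$ or $5$. Using $\chi_\epsilon$, the two first order equations extend to $\ft^d$. So $\tau$
has the form (\ref{ker}), with $\ft$ in place of $\fg$. Both $\pi$ and $\dd^rY_a$ are odd under Weyl
reflections. The invariance of $\phi$ thus forces $h$ to be odd in both cases, hence divisible by
$\pi$. Since $\deg\pi=n-r$, we obtain $\deg\phi\ge n$ for $d=3$ and $\deg\phi\ge2n$ for $d=5$.

Let $d=2$. We first show that $|\tau|$ is locally bounded on $\ft^2$. Consider a point on exactly one
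wall, and let $\zeta=\rho\,\e^{\i\vartheta}$ be the complex coordinate normal to that wall. Write
$\tau=\tau_0+\dd\bar\zeta\wedge\tau_1$. As $\phi$ is invariant under $\zeta\to-\zeta$, the form
$\tau_0$ contains only angular modes $\e^{\i m\vartheta}$ with $m\in\frac12+2\mathbb Z$, and $\tau_1$
only the modes $m+1$. On each such pair, the normal part of $\delta+\delta^*$ is equivalent to
\[
\begin{pmatrix}0&-\partial_\rho-\kappa/\rho\\ \partial_\rho-\kappa/\rho&0\end{pmatrix}
\quad\textrm{on }{\rm L}^2(\mathbb R_+,\dd\rho)\otimes\mathbb C^2\ ,\qquad
\kappa=m+\tfrac12\ .
\]
Since $|\kappa|\ge1$, one of the solutions $\rho^{\pm\kappa}$ is not square integrable at $0$. By Weyl's
limit point criterion, this operator is essentially self-adjoint on forms with compact support in
$\mathbb R_+$. The tangential part of $\delta+\delta^*$ is bounded on bounded sets of tangential momenta.
So $\delta+\delta^*$ is essentially self-adjoint on smooth forms of this symmetry which vanish near
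$\zeta=0$. On such forms $\|(\delta+\delta^*)\varphi\|=\|\nabla\varphi\|$. Applying this to $\tau$ times a
symmetric cutoff, we see that $|\tau|$ belongs to $H^1$ near the point.

On $\mathcal R$ the components of $\tau$ have definite angular momenta. By (\ref{free}) they satisfy
$\Delta\tau=(|z|^2+B')\tau$ with a constant matrix $B'$, and Kato's inequality gives
$\Delta|\tau|\ge-C|\tau|$. Using $\chi_\epsilon$, this inequality extends to the points on exactly one
wall. The remaining points lie in finitely many subspaces of codimension $4$. A cutoff at distance
$\epsilon$ from them has second derivatives bounded in ${\rm L}^2_{\rm loc}$ and supported in a shrinking
set. Since $|\tau|\in{\rm L}^2$, the inequality extends to all of $\ft^2$. A nonnegative subsolution is
locally bounded, as claimed.

Consequently there are real cutoffs $\chi\in C_0^\infty(\mathcal R)$, tending to $1$, with
$\||\nabla\chi|\tau\|\to0$. By (\ref{free}),
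\[
4(\chi\tau,N_0\chi\tau)\le(\chi\tau,\tilde H(0)\chi\tau)=\||\nabla\chi|\tau\|^2\to0\ .
\]
So $\phi$ is a $0$-form, and $\phi=h\,\e^{-f}$ with $h$ holomorphic on $\mathcal R$. Locally
$|h|\le C|\pi|^{-1/2}$, so $h$ is entire and $\deg\phi\ge0$. \hfill$\square$

\head{Proof of Proposition \ref{conc}.} It suffices to prove the claim along a subsequence. By (\ref{apr})
we may assume that $J$ has the same value on all $\psi_k$, and that $|\psi_k|^2\dd X$ converges to a
probability measure $\mathbb P$, together with its second moments. From $g^2V\le H+Cg|X|$ we get
$(\psi_k,V\psi_k)\to0$. So $\mathbb P$ is supported on the commuting $d$-tuples, that is, on $G\cdot\ft^d$.

The eigenvalues tend to zero, so $\tilde Q\psi_k\to0$ and $\tilde Q^*\psi_k\to0$. Since $J\le1<n/2$,
Lemmas~\ref{reg} and \ref{liou} give $\phi=0$, and hence $\mathbb P(G\cdot\mathcal R)=0$.

The points $x$ with $\pi(z)=0$ but $\alpha(x)\ne0$ for all $\alpha$ form a Lebesgue null set in $\ft^d$, which
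is covered by countably many rotated copies of $\mathcal R$. The first statement of Lemma~\ref{reg}, applied
to the rotated sequences, shows that their orbits carry no mass. Lemma~\ref{sing} covers all remaining
$x\ne0$. Hence $\mathbb P$ is the point mass at $X=0$, and $\||X|\psi_k\|\to0$. \hfill$\square$

\begin{thebibliography}{99}
\bibitem{bl} K. Bajaj, H.W. Lin, Solving the SU(2) BFSS model, arXiv:2611.14512.
\bibitem{ch} P.R. Chernoff, Essential self-adjointness of powers of generators of hyperbolic equations,
J. Funct. Anal. {\bf 12} (1973) 401.
\bibitem{dwhn} B. de Wit, J. Hoppe, H. Nicolai, On the quantum mechanics of supermembranes,
Nucl. Phys. B {\bf 305} (1988) 545.
\bibitem{dwln} B. de Wit, M. L\"uscher, H. Nicolai, The supermembrane is unstable,
Nucl. Phys. B {\bf 320} (1989) 135.
\bibitem{fghhy} J. Fr\"ohlich, G.M. Graf, D. Hasler, J. Hoppe, S.-T. Yau, Asymptotic form of zero energy
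wave functions in supersymmetric matrix models, hep-th/9904182.
\bibitem{fh} J. Fr\"ohlich, J. Hoppe, On zero-mass ground states in super-membrane matrix models,
Commun. Math. Phys. {\bf 191} (1998) 613.
\bibitem{gv} D. Gontier, H. Van Den Bosch, The Keller problem for the lowest positive eigenvalue of Dirac
operators with Lorentz scalar potentials, arXiv:2610.36240.
\bibitem{ghh} G.M. Graf, D. Hasler, J. Hoppe, No zero energy states for the supersymmetric $x^2y^2$
potential, math-ph/0109032.
\bibitem{hh1} D. Hasler, J. Hoppe, Zero energy states of reduced super Yang-Mills theories in $d+1=4,6$ and
$10$ dimensions are necessarily Spin($d$) invariant, hep-th/0211226.
\bibitem{hh2} D. Hasler, J. Hoppe, Asymptotic factorisation of the ground-state for SU($N$)-invariant
supersymmetric matrix-models, hep-th/0206043.
\bibitem{hy} J. Hoppe, S.-T. Yau, Absence of zero energy states in reduced SU($N$) 3d supersymmetric Yang
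Mills theory, hep-th/9711169.
\bibitem{ks} V.G. Kac, A.V. Smilga, Normalized vacuum states in $N=4$ supersymmetric Yang-Mills quantum
mechanics with any gauge group, hep-th/9908096.
\bibitem{k} T. Kato, {\em Perturbation Theory for Linear Operators}, Springer, 1976.
\bibitem{l} D. Lundholm, Weighted supermembrane toy model, arXiv:0904.4517.
\bibitem{mns} G. Moore, N. Nekrasov, S. Shatashvili, D-particle bound states and generalized instantons,
hep-th/9803265.
\bibitem{m} E. Mourre, Absence of singular continuous spectrum for certain self-adjoint operators,
Commun. Math. Phys. {\bf 78} (1981) 391.
\bibitem{oai} OpenAI, The unique threshold bound state of the SU($N$) BFSS model, preprint (2026),
github.com/openai/math.
\bibitem{pr} M. Porrati, A. Rozenberg, Bound states at threshold in supersymmetric quantum mechanics,
Nucl. Phys. B {\bf 515} (1998) 184.
\bibitem{ss1} S. Sethi, M. Stern, D-brane bound states redux, Commun. Math. Phys. {\bf 194} (1998) 675.
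\bibitem{ss2} S. Sethi, M. Stern, Invariance theorems for supersymmetric Yang-Mills theories, hep-th/0001189.
\bibitem{sim} B. Simon, Some quantum operators with discrete spectrum but classically continuous spectrum,
Ann. Phys. {\bf 146} (1983) 209.
\bibitem{w} E. Witten, Supersymmetry and Morse theory, J. Diff. Geom. {\bf 17} (1982) 661.
\bibitem{y} P. Yi, Witten index and threshold bound states of D-branes, Nucl. Phys. B {\bf 505} (1997) 307.
\end{thebibliography}

\end{document}
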